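\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarkth}[theorem]{Remark}
\newenvironment{remark}{\begin{remarkth}\upshape}{\hfill$\diamond$\end{remarkth}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\WO}{\mathit{WO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title{Foliations from flows on Lie algebroids: Rigid classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Flows of vertical sections of a Lie algebroid are used as gluing maps in the construction of foliations. For $q=5$ and for every $q\geq7$ we obtain real analytic foliations of codimension $q$ on closed manifolds for which rigid secondary classes in $H^*(\WO_q)$ are nonzero. We prove the linear independence of a family of such classes whose size grows exponentially with $q$. The same construction shows that the real Pontryagin classes of foliations of codimension $q$ satisfy no universal relation in degrees up to $8q/5$.
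\end{abstract}

\maketitle

\section{Introduction}

Bott~\cite{Bott70} proved that the real Pontryagin ring of the normal bundle of a foliation of codimension $q$ vanishes in degrees greater than $2q$. His argument leads to the secondary characteristic classes. Together with the Pontryagin classes, they are described by a homomorphism
$$
\Delta\colon H^*(\WO_q)\longrightarrow H^*(B\Gamma_q;\R)
$$
from the cohomology of a finite-dimensional algebra to that of Haefliger's classifying space~\cite{Bott72,BoHa}. Whether $\Delta$ is injective is one of the oldest questions of the theory. A positive answer was announced by Fuks~\cite{Fuks}, but we know of no complete proof, and the question is regarded as open (see the survey~\cite{Hu09}).

Heitsch~\cite{He73} singled out the \textsl{rigid} secondary classes, which are constant along every smooth deformation of a foliation. The constructions of Thurston~\cite{Th72}, Kamber and Tondeur~\cite{KaTo}, Baker~\cite{Baker} and Heitsch~\cite{He78} show that many of the non-rigid classes are nonzero. For rigid classes, the closest earlier results are those of Hurder~\cite{Hu81,Hu24}. They concern foliations with a trivialized normal bundle, and the classes he detects are defined by means of the trivialization. To our knowledge, no rigid secondary class in $H^*(\WO_q)$, where no framing is available, has been shown to be nonzero for any foliation. The aim of this paper is to solve this existence problem.

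We will construct, for $q=5$ and for every $q\geq7$, a real analytic foliation of codimension $q$ on a closed manifold with a nonzero rigid secondary class. The first case is the class $h_3c_2^2\in H^{13}(\WO_5)$. For odd $q$ a single foliation carries $2^{(q-3)/2}-1$ linearly independent rigid secondary classes. These statements are particular cases of an independence theorem, Theorem~\ref{main}.

The construction also gives information on the Pontryagin classes. By Thurston's connectivity theorem~\cite{Th74} they satisfy no universal relation in degrees up to $q+2$. By taking products one detects certain classes in higher degrees, up to Bott's bound $2q$ (see~\cite{Hu24}). We will extend the range in which there is no relation at all to $8q/5$.

Our gluing maps resemble the variations in the variational calculus of Mart\'{\i}nez~\cite{Martinez}. The fields in that theory are the sections of a morphism of Lie algebroids $\pi\colon E\to F$ which are themselves morphisms. They are varied by composition with the flow of a vertical section, which preserves the morphism condition exactly, however the section depends on the base point. There $F$ is a tangent bundle. Here $F$ is a foliation, and we use the same flows to glue local morphisms together. The sections we take depend on the transverse coordinates, and this dependence produces Chern classes. An arithmetic group acting on the same coordinates produces the classes of a flat bundle. Each of these transverse directions is thus used twice, which is what makes it possible to reach the rigid classes.

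The ingredients of the construction are classical. They are foliated principal bundles and the classes of flat bundles~\cite{KaTo,Borel}, Heisenberg nilmanifolds, cocompact lattices of unitary type~\cite{BoHC,Morris}, and the Seifert fibration of $S^3$ with weights $(1,2)$.

\smallskip

The paper is arranged in the following way. Section~\ref{preliminaries} recalls the characteristic classes of foliations and computes them for a triangular normal bundle. In section~\ref{flows} we glue morphisms by flows. In section~\ref{arithmetic} we build a torus bundle of this kind with arithmetic symmetry, and in section~\ref{associated} we transfer its Chern classes to the normal bundle of a foliation. The independence theorems are proved in section~\ref{independence}, and section~\ref{examples} contains some examples.

\subsection*{Notation}
Manifolds and foliations are of class $C^\infty$, and cohomology has real coefficients unless we say otherwise. A foliation of $M$ is identified with the Lie subalgebroid $F\subset TM$ tangent to its leaves, and $\nu_F=TM/F$ is its normal bundle. We write $\T^n=\R^n/\Z^n$. Pullbacks of bundles and classes by bundle projections are not indicated.

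For a partition $\lambda$ we denote by $|\lambda|$ the sum of its parts, by $\ell(\lambda)$ the number of parts, and by $\ell'(\lambda)$ the number of parts greater than $1$. The monomial symmetric function of type $\lambda$ is $\mu_\lambda$. It vanishes when there are fewer than $\ell(\lambda)$ variables.

\section{Preliminaries on characteristic classes}
\label{preliminaries}

We refer to~\cite{Bott72,BoHa,KaTo} for the standard facts collected in this section.

\subsection*{The characteristic homomorphism}
For a connection $\nabla$ with curvature $R$ on a real vector bundle over $M$, define the forms $c_i(\nabla)$ by
$$
\det\Bigl(1+\frac{t}{2\pi}R\Bigr)=\sum_i t^ic_i(\nabla).
$$
The form $c_{2j}(\nabla)$ represents the Pontryagin class $p_j$. If $\nabla^0$ is a metric connection, then $c_i(\nabla^0)=0$ for odd $i$. For such $i$, regard $(1-s)\nabla^0+s\nabla$ as a connection over $[0,1]\times M$ and integrate its form $c_i$ over $[0,1]$. The result is a form $h_i(\nabla^0,\nabla)$ with differential $c_i(\nabla)$.

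Give the variable $c_i$ weight $i$ and degree $2i$. The differential algebra $\WO_q$ is
$$
\WO_q=\bigwedge(h_i : i\text{ odd},\ i\leq q)\otimes
\R[c_1,\ldots,c_q]/(\text{weight}>q),
$$
with $\deg h_i=2i-1$, $dh_i=c_i$ and $dc_i=0$. For a set $I$ of odd indices, $h_I$ is the product of the $h_i$, $i\in I$, in increasing order.

Let $F$ be a foliation of codimension $q$ on $M$. The Lie bracket defines a partial connection on $\nu_F$ in the directions of $F$, and a connection which extends it is called a \emph{Bott connection}. If $\nabla$ is a Bott connection and $\nabla^0$ is a metric connection on $\nu_F$, the forms above define a homomorphism $\WO_q\to\Omega(M)$. The induced map
$$
\Delta_F\colon H^*(\WO_q)\to H^*(M)
$$
does not depend on the choices. It is the composition of $\Delta$ with the pullback by the classifying map $M\to B\Gamma_q$.

\subsection*{Rigid classes}
A class is \emph{rigid} if it lies in the image of the restriction map $H^*(\WO_{q+1})\to H^*(\WO_q)$. Heitsch~\cite{He73} proved that, for a smooth family $F_s$ of foliations on $M$ and a rigid class $x$, the class $\Delta_{F_s}(x)$ does not depend on $s$.

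Let $c$ be a polynomial in the $c_j$, homogeneous of weight $w\leq q$. Then $h_Ic$ is a cocycle if $i+w\geq q+1$ for all $i\in I$, and its class is rigid if $i+w\geq q+2$ for all $i\in I$. The class is called \emph{secondary} when $I$ is not empty.

\subsection*{Flat bundles}
Let $W$ be a real vector bundle with a flat connection $\nabla^\flat$. The forms $h_i(\nabla^0,\nabla^\flat)$ are closed, and their classes $b_i(W)$, of degree $2i-1$, do not depend on the metric connection $\nabla^0$. Since $i$ is odd, the dual flat bundle has $b_i(W^*)=-b_i(W)$.

We will use the following classical fact~\cite{KaTo,Borel}. Let $D=\SL_m(\R)/\mathrm{SO}(m)$, let $\Lambda\subset\SL_m(\R)$ be a torsion-free cocompact lattice, and let $W=D\times_\Lambda\R^m$ be the standard flat bundle over $N=\Lambda\backslash D$. Then $b_1(W)=0$, and the products
\begin{equation}
\label{borel}
b_I=\prod_{i\in I}b_i(W),\qquad I\subset\{i\text{ odd}: 3\leq i\leq m\},
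\end{equation}
are linearly independent in $H^*(N)$. Indeed, they are represented by linearly independent invariant forms on $D$, and such forms are harmonic on the closed manifold $N$.

\subsection*{Triangular normal bundles}
The foliations that we will construct are all covered by the next formula.

\begin{proposition}
\label{triangular}
Let $Q\subset\nu_F$ be a subbundle preserved by the partial connection. Assume that $Q$ has a metric which is parallel along the leaves, and that the partial connection on $W=\nu_F/Q$ extends to a flat connection. If $c$ is a polynomial in $c_2,c_4,\ldots$ and $h_Ic$ is a cocycle, then
$$
\Delta_F[h_Ic]=
\prod_{i\in I}\Bigl(\sum_{0\leq 2j<i}b_{i-2j}(W)\,p_j(Q)\Bigr)\cdot
c\bigl(p_1(Q),p_2(Q),\ldots\bigr).
$$
\end{proposition}
\begin{proof}
Choose a splitting $\nu_F=Q\oplus W$. Extend the partial connection of $Q$ to a metric connection $\nabla^Q$, by using any metric connection in the directions of a complement of $F$. Let $\nabla^\flat$ be the flat connection on $W$, and let $\nabla^W$ be a metric one. The partial connection on $\nu_F$ is block triangular. Hence there is a $1$-form $B$ with values in $\operatorname{Hom}(W,Q)$ such that
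$$
\nabla=(\nabla^Q\oplus\nabla^\flat)+B
$$
is a Bott connection. We take $\nabla^0=\nabla^Q\oplus\nabla^W$.

The connection $(1-s)\nabla^0+s\nabla$ over $[0,1]\times M$ is block triangular, with diagonal blocks $\nabla^Q$ and $(1-s)\nabla^W+s\nabla^\flat$. The determinant which defines its forms $c_i$ is therefore the product of the determinants of these two blocks. The first block does not involve $s$, and its forms of odd index vanish. It follows that $c_i(\nabla)=c_i(\nabla^Q)$ and that
$$
h_i(\nabla^0,\nabla)=\sum_{0\leq 2j<i}h_{i-2j}(\nabla^W,\nabla^\flat)\wedge c_{2j}(\nabla^Q).
$$
All the forms on the right are closed, and the formula follows.
\end{proof}

\section{Morphisms and flows}
\label{flows}

Let $F$ be a foliation on a manifold $Y$ and let $P\to Y$ be a principal $\T^n$-bundle. The elements of the Atiyah algebroid $TP/\T^n$ which project into $F$ form a Lie algebroid $E$. The projection $\pi\colon E\to F$ is a surjective morphism with kernel $Y\times\R^n$.

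\subsection*{Flow of a vertical section}
In a local trivialization of $P$ we have $E=F\times\R^n$. A section of $\pi$ has the form $\Phi(X)=(X,A(X))$, where $A$ is an $\R^n$-valued $1$-form on $F$. It is a morphism of Lie algebroids if and only if $d_FA=0$, where $d_F$ is the differential along the leaves.

A $\pi$-vertical section of $E$ is an $\R^n$-valued function $\sigma$. Its flow, in the sense of~\cite{Martinez}, is
$$
\Psi_s(X,a)=\bigl(X,a+s\,d_F\sigma(X)\bigr),
$$
and it is induced by the automorphisms $(y,\theta)\mapsto(y,\theta+s\sigma(y))$ of $P$. Composition with $\Psi_s$ replaces $A$ by $A+s\,d_F\sigma$. In particular, the flow fixes every morphism when $\sigma$ is constant along the leaves. If $F=TY$, such a section is locally constant. For a foliation of positive codimension it can be any function of the transverse coordinates.

\subsection*{Gluing}
We say that $P$ is \emph{glued by transverse flows} if it is given with an atlas of local trivializations whose transition maps are
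$$
(y,\theta)\mapsto(y,\theta+\sigma(y)),\qquad\text{with } d_F\sigma=0.
$$
The local morphisms $A=0$ then agree on the overlaps and define a global morphism $\Phi\colon F\to E$. Thus $P$ is a foliated bundle in the sense of~\cite{KaTo}. The morphism $\Phi$ lifts $F$ to every associated bundle, and we will use this in the following form.

\begin{proposition}
\label{gluing}
Let $P$ be glued by transverse flows, and let $\T^n$ act on a manifold $X$ preserving a foliation $F_X$. Then the local product foliations $F\times F_X$ define a foliation $F_M$ on $M=P\times_{\T^n}X$. There is an exact sequence of bundles with partial connections
$$
0\to Q\to\nu_{F_M}\to\nu_F\to0,\qquad Q=P\times_{\T^n}\nu_{F_X}.
$$
A $\T^n$-invariant metric on $\nu_{F_X}$ which is parallel along $F_X$ induces a metric on $Q$ which is parallel along $F_M$.
\end{proposition}
\begin{proof}
The transition maps of $M$ are $(y,x)\mapsto(y,\sigma(y)\cdot x)$. On each plaque of $F$ the function $\sigma$ is constant, and its value acts by an automorphism of $F_X$. Hence the product foliations agree on the overlaps. The exact sequence is induced by the projection $M\to Y$, and the metric on $Q$ is well defined because it is invariant. The assertions about partial connections are local, and they are clear for a product foliation.
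\end{proof}

\section{An arithmetic torus bundle}
\label{arithmetic}

Fix integers $m,n\geq1$. We will construct a bundle glued by the flows of affine sections $\sigma(t)=vt+z$, where $t\in\R^m$ is a transverse coordinate.

\subsection*{The lattice}
Let $\cO=\Z[2^{1/4}]\subset\R$, and let $\tau$ be the automorphism of $\cO$ which changes the sign of $2^{1/4}$. The group
$$
\bigl\{g\in\SL_m(\cO) : \tau(g)^{\mathsf T}g=1\bigr\}
$$
is a cocompact lattice in $\SL_m(\R)$. Indeed, it is an arithmetic subgroup of a special unitary group over $\Q(\sqrt2)$, whose forms at the two real places are $\SL_m(\R)$ and the compact group $\mathrm{SU}(m)$, so that the compactness criterion applies~\cite{BoHC,Morris}. We take for $\Lambda$ a torsion-free subgroup of finite index, and we define $D$, $N$ and $W$ as in section~\ref{preliminaries}.

Let $K=\cO\otimes_\Z\R\cong\R\times\R\times\C$. This real algebra contains $\cO$ as a lattice and $\R$ as the multiples of $1$, and inside $K$ we have $\cO\cap\R=\Z$. The original inclusion $\cO\subset\R$ extends to a homomorphism of real algebras $\iota\colon K\to\R$.

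\subsection*{The bundle}
For a commutative ring $S$, let $U(S)$ be the set of triples $(u,v,z)$, where $u\in S^m$, $z\in S^n$ and $v$ is an $n\times m$ matrix over $S$. It is a nilpotent group with product
$$
(u,v,z)(u',v',z')=(u+u',\ v+v',\ z+z'+vu').
$$
The group $\SL_m(S)$ acts on it by the automorphisms $(u,v,z)\mapsto(gu,vg^{-1},z)$. The semidirect product $\Pi=U(\cO)\rtimes\Lambda$ acts on $D\times U(K)$. The element given by $(u_0,v_0,z_0)$ and $g$ acts by $g$ on $D$, and on $U(K)$ by
\begin{equation}
\label{action}
(u,v,z)\mapsto(u_0+gu,\ v_0+vg^{-1},\ z_0+z+v_0gu).
\end{equation}
This action is free and properly discontinuous. The quotient
$$
P=\Pi\backslash\bigl(D\times U(K)\bigr)
$$
is a bundle over $N$ whose fiber is the compact nilmanifold $U(\cO)\backslash U(K)$.

The central subgroup $\R^n\subset K^n$ acts on $P$ by translations of $z$. Since $\cO\cap\R=\Z$, the stabilizer of every point is $\Z^n$. Therefore $P$ is a principal $\T^n$-bundle over the closed manifold $Y=P/\T^n$, and $Y$ is again a bundle over $N$.

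\subsection*{The foliation}
Put $t=\iota(u)\in\R^m$ and $\theta=\iota(z)\in\R^n$. By~\eqref{action}, these functions transform as
\begin{equation}
\label{transition}
t\mapsto gt+\iota(u_0),\qquad \theta\mapsto\theta+\iota(v_0)gt+\iota(z_0).
\end{equation}
The local submersions $t$ define a foliation $F$ of codimension $m$ on $Y$. Its normal bundle is $W$, and the flat connection of $W$ extends the partial connection. The functions $\theta$, taken modulo $\Z^n$, are $\T^n$-equivariant, so they give local trivializations of $P$. The second formula in~\eqref{transition} says that $P$ is glued by transverse flows.

The $K^n$-valued form $dz-v\,du$ is invariant under~\eqref{action}. Hence
$$
\alpha=\iota(dz-v\,du)=d\theta-\iota(v)\,dt
$$
is a principal connection on $P$. The components of its curvature are
$$
\omega_j=\sum_{k=1}^m dt_k\wedge d\,\iota(v_{jk}),\qquad j=1,\ldots,n.
$$
Let $L_j\to Y$ be the complex line bundle associated with the $j$-th factor of $\T^n$, and let $e_j\in H^2(Y)$ be its first Chern class, so that $e_j=\pm[\omega_j]$. For a multi-index $a=(a_1,\ldots,a_n)$ with $|a|>m$ we have $\omega^a=0$, because there are only $m$ forms $dt_k$. There are no other relations among the $e_j$, even with coefficients in $H^*(N)$.

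\begin{proposition}
\label{base}
Let $\beta_a\in H^*(N)$ be classes such that $\sum_{|a|\leq m}\beta_a\,e^a=0$ in $H^*(Y)$. Then all the $\beta_a$ vanish.
\end{proposition}
\begin{proof}
We work with complex coefficients, and we may replace $e_j$ by $[\omega_j]$. Let $\mathfrak u$ be the complexified Lie algebra of $U(K)/\R^n$, and let $r=\dim\mathfrak u$, which is the dimension of the fibers of $Y\to N$. The semisimple group
$$
G=\SL_m(K\otimes_\R\C)\cong\SL_m(\C)^4
$$
acts on $\mathfrak u$ by automorphisms. Let $\cC=(\bigwedge\mathfrak u^*)^G$ be the differential algebra of $G$-invariant elements. An element of $\cC$ is a left-invariant form on $U(K)/\R^n$, and its pullback to $D\times U(K)/\R^n$ is $\Pi$-invariant. In this way $\cC$ is a differential subalgebra of the complex forms on $Y$. It contains the forms $\omega_j$.

We first show that $H^*(\cC)$ satisfies Poincar\'e duality. As $G$ is connected and semisimple, $\cC^r=\bigwedge^r\mathfrak u^*$. The wedge pairing on $\bigwedge\mathfrak u^*$ is nondegenerate and $G$-invariant, so by complete reducibility its restriction to $\cC$ is nondegenerate. As $\mathfrak u$ is nilpotent, the differential vanishes on $\cC^{r-1}$. Hence the differential is its own adjoint up to sign, and the induced pairing on $H^*(\cC)$ is nondegenerate. Moreover, a real generator of $\cC^r$ restricts to a volume form on each fiber of $Y\to N$. Thus these fibers are oriented, and integration over them identifies $\cC^r$ with $\C$.

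Next we show that the classes of the $\omega^a$, $|a|\leq m$, are linearly independent in $H^*(\cC)$. The inclusion $\R\subset K$ gives an abelian subgroup $U(\R)/\R^n$ of $U(K)/\R^n$, with real coordinates $u_k$ and $v_{jk}$. Exact elements of $\cC$ restrict to zero on this subgroup, while $\omega_j$ restricts to $\sum_k du_k\wedge dv_{jk}$. Choose indices $j_1,\ldots,j_{|a|}$ among which each $j$ occurs $a_j$ times. The restriction of $\omega^a$ contains the monomial
$$
\bigwedge_{k=1}^{|a|}du_k\wedge dv_{j_kk}
$$
with coefficient $a_1!\cdots a_n!$, and this monomial occurs in no other $\omega^{a'}$. This proves the independence.

By duality there are closed forms $\kappa_a\in\cC^{r-2|a|}$, for $|a|\leq m$, such that the fiber integral of $\omega^{a'}\wedge\kappa_a$ equals $\delta_{aa'}$ whenever $|a'|=|a|$. If $|a'|<|a|$, this integral vanishes because the form has degree less than $r$. If $|a'|>|a|$, the form itself vanishes, since it lies in $\cC$ and has degree greater than $r$. Multiplying the given relation by $[\kappa_a]$ and integrating over the fibers, we obtain $\beta_a=0$.
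\end{proof}

\begin{remark}
With $\Z$ in place of $\cO$ and $n=1$, the fiber of $Y\to N$ would be the product of a torus and its dual, and $L_1$ would be the Poincar\'e line bundle. We use $\cO$ because $\SL_m(\Z)$ is not cocompact for $m\geq2$, so that~\eqref{borel} does not apply to it. All the additional directions introduced by $\cO$ are tangent to the leaves of $F$.
\end{remark}

\section{The associated foliations}
\label{associated}

The classes $e_j$ are not yet classes of a normal bundle. We now let each circle of $\T^n$ act on a foliation of codimension two.

\subsection*{The fiber}
Fix $k=\dim Y+n$. Let the unit circle act on $S^3\times S^{2k+1}\subset\C^2\times\C^{k+1}$ by
$$
\zeta\cdot(w_1,w_2,w)=(\zeta w_1,\zeta^2w_2,\zeta w).
$$
The action is free, and we denote the quotient by $Z$. It is the unit sphere bundle of $H\oplus H^2$, where $H$ is the hyperplane bundle over $\CP^k$.

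On $S^3$ alone the action is locally free and isometric. Its orbits form a foliation of codimension two, and the round metric induces on the normal bundle a metric which is parallel along the leaves. The products of these orbits with $S^{2k+1}$ project to the leaves of a foliation $F_Z$ of codimension two on $Z$, with the same property. Let $\theta\in\T^1$ act on $Z$ by multiplying $w_2$ by $\exp(2\pi i\theta)$. This action preserves $F_Z$ and the metric on its normal bundle.

\begin{definition}
We denote by $M_{m,n}$ the closed manifold $P\times_{\T^n}Z^n$, and by $F_{m,n}$ the foliation of codimension $m+2n$ defined on it by Proposition~\ref{gluing}.
\end{definition}

All the data in this construction are real analytic. The foliation $F_{m,n}$ satisfies the hypotheses of Proposition~\ref{triangular}. The flat quotient is $W$, and $Q=Q_1\oplus\cdots\oplus Q_n$ is a sum of plane bundles, one for each factor $Z$.

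\subsection*{Cohomology}
The manifold $M_{m,n}$ is the fibered product, over $Y\times(\CP^k)^n$, of the unit sphere bundles of
$$
V_j=H_j\oplus(H_j^2\otimes L_j),\qquad j=1,\ldots,n,
$$
where $H_j$ is the hyperplane bundle of the $j$-th factor. Let $\xi_j$ be the first Chern class of $H_j$. The Euler class of $V_j$ is $\xi_j(2\xi_j+e_j)$. Consider the ring
$$
\cR=H^*(N)\otimes
\R[e_1,\ldots,e_n,\xi_1,\ldots,\xi_n]\big/
\bigl(e^a\text{ for }|a|>m,\ \ \xi_j(2\xi_j+e_j)\bigr).
$$
It is a free $H^*(N)$-module. A basis consists of the products of a monomial $e^a$, with $|a|\leq m$, by a square-free monomial in the $\xi_j$. The total degree in the variables $e_j$ and $\xi_j$ defines a grading of $\cR$, which we call the \emph{polynomial degree}.

\begin{proposition}
\label{total}
The natural map $\cR\to H^*(M_{m,n})$ is injective. The total Pontryagin class of $Q$ is $\prod_j(1+x_j^2)$, where $x_j=3\xi_j+e_j$. For every $r\geq1$ we have
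\begin{equation}
\label{powers}
x_j^r=e_j^r+\gamma_r\,\xi_je_j^{r-1},\qquad
\gamma_r=2\bigl(1-(-\tfrac12)^r\bigr)\neq0.
\end{equation}
\end{proposition}
\begin{proof}
Let $M_\infty$ be the analogous fibered product over $Y\times(\CP^\infty)^n$. Up to a factor $2$, the Euler class of $V_j$ is a monic polynomial in $\xi_j$ with coefficients in $H^*(Y)$. Hence these classes form a regular sequence in $H^*(Y)[\xi_1,\ldots,\xi_n]$. The Gysin sequence, applied $n$ times, gives
$$
H^*(M_\infty)=H^*(Y)[\xi_1,\ldots,\xi_n]\big/\bigl(\xi_j(2\xi_j+e_j)\bigr).
$$
This ring is free over $H^*(Y)$ on the square-free monomials in the $\xi_j$. It contains $\cR$ by Proposition~\ref{base}, and it vanishes in degrees greater than $\dim Y+2n$. The pair $(M_\infty,M_{m,n})$ is $(2k+1)$-connected and $2k\geq\dim Y+2n$, so that the restriction to $M_{m,n}$ is injective.

At a point $(w_1,w_2)\in S^3$ the orbit is tangent to $(iw_1,2iw_2)$. The Hermitian product of this vector with $(w_1,w_2)$ has modulus $|w_1|^2+2|w_2|^2\neq0$. Hence the complex line orthogonal to $(w_1,w_2)$ is a complement to the orbit in $TS^3$, and these complements are invariant under both circle actions. They identify $Q_j$ with a complex line bundle such that $Q_j\oplus\C\cong V_j$. The Euler class of $Q_j$ is therefore the first Chern class of $V_j$, which is $3\xi_j+e_j$.

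Finally, the relation $2\xi_j^2=-\xi_je_j$ gives $\xi_jx_j=-\frac12\xi_je_j$. By induction we obtain~\eqref{powers}, with $\gamma_1=3$ and $\gamma_{r+1}=3-\frac12\gamma_r$. The stated value of $\gamma_r$ solves this recursion.
\end{proof}

\begin{proposition}
\label{monomials}
Let $I$ range over the sets in~\eqref{borel}, and let $\lambda$ range over the partitions with exactly $n$ parts such that $2|\lambda|-n\leq m$. Then the classes
$$
b_I\,\mu_\lambda(x_1^2,\ldots,x_n^2)
$$
are linearly independent in $\cR$.
\end{proposition}
\begin{proof}
Let $\tilde\lambda$ be the partition with parts $2\lambda_j-1$. By~\eqref{powers}, the coefficient of $\xi_1\cdots\xi_n$ in the given class is
$$
\gamma_{2\lambda_1}\cdots\gamma_{2\lambda_n}\ b_I\ \mu_{\tilde\lambda}(e_1,\ldots,e_n).
$$
The polynomials $\mu_{\tilde\lambda}$ have degree $2|\lambda|-n\leq m$, and distinct ones have no monomial in common. Since the $b_I$ are linearly independent, so are these coefficients.
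\end{proof}

\begin{remark}
The unequal weights in the action on $S^3$ are needed for this range of $\lambda$. With the Hopf fibration one finds $x_j^2=e_j^2$, and $x_j^{m+1}$ vanishes for odd $m$. With the weights $(1,2)$ it is a nonzero multiple of $\xi_je_j^m$.
\end{remark}

\section{Independence of characteristic classes}
\label{independence}

For a partition $\lambda$, let $s_\lambda\in\R[c_2,c_4,\ldots]$ be the polynomial which becomes $\mu_\lambda$ when each $c_{2j}$ is replaced by the $j$-th elementary symmetric function. It has weight $2|\lambda|$, and the $s_\lambda$ form a basis of $\R[c_2,c_4,\ldots]$.

\subsection*{Secondary classes}
We can now describe the classes which are detected by the foliations $F_{m,n}$.

\begin{definition}
Let $\lambda$ be a nonempty partition and let $I$ be a set, possibly empty, of odd integers greater than $1$. The pair $(I,\lambda)$ is \emph{$q$-admissible} if
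$$
2|\lambda|+\ell(\lambda)\leq q
\qquad\text{and}\qquad
q-2|\lambda|<i\leq q-2\ell(\lambda)\quad\text{for all } i\in I.
$$
\end{definition}

For such a pair, $h_Is_\lambda$ is a cocycle of $\WO_q$. Its class is rigid if $i+2|\lambda|\geq q+2$ for all $i\in I$.

\begin{theorem}
\label{main}
Every nontrivial linear combination of the cocycles $h_Is_\lambda$, with $(I,\lambda)$ $q$-admissible, defines a nonzero characteristic class of one of the foliations $F_{q-2n,n}$, where $1\leq n\leq q/3$. In particular, the classes $\Delta[h_Is_\lambda]$ are linearly independent in $H^*(B\Gamma_q)$.
\end{theorem}
\begin{proof}
Let $n$ be the least value of $\ell(\lambda)$ among the terms with nonzero coefficient. Admissibility gives $3n\leq q$. We put $m=q-2n\geq1$ and evaluate the combination on $F_{m,n}$.

By Propositions~\ref{triangular} and~\ref{total}, the class of $h_Is_\lambda$ lies in the subring $\cR$ of $H^*(M_{m,n})$, where it is equal to
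$$
\bigl(b_I+\text{terms of positive polynomial degree}\bigr)\,
\mu_\lambda(x_1^2,\ldots,x_n^2).
$$
The terms with $\ell(\lambda)>n$ vanish. For the terms with $\ell(\lambda)=n$, admissibility gives $2|\lambda|-n\leq m$, and $i\leq m$ for all $i\in I$.

Let $d$ be the least value of $|\lambda|$ among the terms with $\ell(\lambda)=n$ and nonzero coefficient. The component of polynomial degree $2d$ of our class is a nontrivial linear combination of the elements $b_I\,\mu_\lambda(x_1^2,\ldots,x_n^2)$ with $\ell(\lambda)=n$ and $|\lambda|=d$. It is nonzero by Proposition~\ref{monomials}.
\end{proof}

\begin{corollary}
\label{rigid}
Let $q=5$ or $q\geq7$. The real analytic foliation $F_{q-2,1}$, of codimension $q$ on a closed manifold, has nonzero rigid secondary classes. More precisely, the following rigid classes have linearly independent values on it, where $I$ ranges over nonempty sets:
\begin{align*}
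&h_I\,c_2^{(q-1)/2},\quad I\subset\{3,5,\ldots,q-2\},&&\text{if $q$ is odd},\\
&h_I\,c_2^{(q-2)/2},\quad I\subset\{5,7,\ldots,q-3\},&&\text{if $q$ is even}.
\end{align*}
\end{corollary}
\begin{proof}
Let $d=\lfloor(q-1)/2\rfloor$, and let $\lambda$ be the partition with the single part $d$. In both cases $(I,\lambda)$ is $q$-admissible and $i+2d\geq q+2$ for all $i\in I$. The proof of Theorem~\ref{main} detects every nontrivial combination of these $h_Is_\lambda$ on $F_{q-2,1}$. For this foliation $Q$ is a plane bundle, so that $s_\lambda$ and $c_2^d$ both take the value $x_1^{2d}$. By Proposition~\ref{triangular}, $h_Is_\lambda$ and $h_Ic_2^d$ have the same characteristic class.
\end{proof}

\subsection*{Pontryagin classes}
When $I$ is empty we can improve the range by treating separately the parts of $\lambda$ equal to $1$. We use Thurston's theorem that the homotopy fiber of the normal bundle map $B\Gamma_q\to B\mathrm{O}(q)$ is $(q+1)$-connected~\cite{Th74}. For $q=2$ it implies that every plane bundle over a $4$-dimensional complex is the normal bundle of a Haefliger structure. In particular, $\CP^2$ has a Haefliger structure of codimension two with $p_1=y^2$, where $y$ generates $H^2(\CP^2)$.

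\begin{theorem}
\label{pontryagin}
The Pontryagin classes $\Delta[s_\lambda]$, with $2|\lambda|+\ell'(\lambda)\leq q$, are linearly independent in $H^*(B\Gamma_q)$. Consequently, the map
$$
H^{4d}(B\mathrm{O}(q);\R)\longrightarrow H^{4d}(B\Gamma_q;\R)
$$
is injective whenever $\lfloor5d/2\rfloor\leq q$, and in particular whenever $4d\leq8q/5$.
\end{theorem}
\begin{proof}
Consider a nontrivial linear combination. Let $l$ be the least number of parts of a partition which occurs in it. Among the partitions which occur and have $l$ parts, let $r$ be the greatest number of parts equal to $1$. Put $n=l-r$ and $m=q-2l$.

Suppose that $\lambda$ occurs and has $l$ parts, $r$ of them equal to $1$. Let $\lambda'$ consist of its other $n$ parts. The hypothesis $2|\lambda|+n\leq q$ is equivalent to
\begin{equation}
\label{range}
2|\lambda'|-n\leq m.
\end{equation}
In particular $m\geq0$, and $m\geq1$ if $n\geq1$. If $n=0$, we let $M_{m,0}$ be $\R^m$ foliated by points.

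The product $M_{m,n}\times(\CP^2)^r$ carries a Haefliger structure of codimension $q$. Since $W$ is flat, the class $s_\lambda$ of this structure is
$$
\mu_\lambda(x_1^2,\ldots,x_n^2,y_1^2,\ldots,y_r^2),\qquad\text{where } y_j^3=0.
$$
It vanishes if $\lambda$ has more than $l$ parts. It also vanishes if $\lambda$ has $l$ parts and fewer than $r$ of them are equal to $1$. For the remaining partitions in our combination it equals
$$
\mu_{\lambda'}(x_1^2,\ldots,x_n^2)\,y_1^2\cdots y_r^2.
$$
If $n\geq1$, these classes are linearly independent by~\eqref{range}, Propositions~\ref{total} and~\ref{monomials}, and the K\"unneth formula. If $n=0$ there is only one of them, and it is nonzero. Hence the combination does not vanish.

For $2d\leq q$, the $s_\lambda$ with $|\lambda|=d$ form a basis of $H^{4d}(B\mathrm{O}(q))$. They all satisfy $\ell'(\lambda)\leq\lfloor d/2\rfloor$, and the last assertion follows.
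\end{proof}

\begin{remark}
If one uses only Thurston's theorem and products, a part $d\geq2$ of $\lambda$ requires $4d-2$ transverse dimensions. In Theorem~\ref{pontryagin} it requires $2d+1$. By Bott's theorem, a nonzero Pontryagin class of degree $4d$ requires at least $2d$.
\end{remark}

\section{Examples}
\label{examples}

\subsection*{Codimension five}
Take $m=3$ and $n=1$. Then $N$ is a closed $5$-manifold, and $b_3$ is a nonzero multiple of its volume class. The differential of $h_3c_2^2$ has weight $7$, so this element is a cocycle in $\WO_6$ and its class in $H^{13}(\WO_5)$ is rigid. Proposition~\ref{triangular} and~\eqref{powers} give
$$
\Delta_{F_{3,1}}[h_3c_2^2]=b_3\,x_1^4=\frac{15}{8}\,b_3\,\xi_1e_1^3\neq0.
$$

\subsection*{Classes which extend to large codimension}
Let $q\geq5$ be odd. The class of $h_{q-2}\,c_2^{(q-1)/2}$ is nonzero on $F_{q-2,1}$. Its differential has weight $2q-3$. Hence the class comes not only from $H^*(\WO_{q+1})$ but from $H^*(\WO_{2q-4})$.

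\subsection*{Foliations which cannot be deformed into each other}
The ring $\cO$ has a second real embedding, which gives a homomorphism $\iota'=\iota\circ\tau\colon K\to\R$. The bundle $P$ and the manifold $M=M_{q-2,1}$ were defined without reference to $\iota$. Using $\iota'$ in place of $\iota$, we get local submersions $t'=\iota'(u)$, a connection $\alpha'$ on $P$, and a second foliation $F'$ of codimension $q$ on $M$.

\begin{proposition}
Let $q=5$ or $q\geq7$. The foliations $F_{q-2,1}$ and $F'$ are homotopic as plane fields on $M$, but they are not joined by any smooth family of foliations.
\end{proposition}
\begin{proof}
The bundle $Q$ is the same for both foliations. Since $\tau(g)=(g^{\mathsf T})^{-1}$ for $g\in\Lambda$, the flat quotient for $F'$ is $W^*$. By Proposition~\ref{triangular}, a class of Corollary~\ref{rigid} in which $I$ has one element takes opposite values on the two foliations. It is rigid and nonzero, so no smooth family joins them.

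A connection $\beta$ on $P$ defines a projection of $TM$ onto the vertical bundle of $M\to Y$, and hence a map $\rho_\beta\colon TM\to Q$. The plane field $F_{q-2,1}$ is the kernel of $(dt,\rho_\alpha)\colon TM\to W\oplus Q$, and $F'$ is the kernel of $(dt',\rho_{\alpha'})$. Identify $W^*$ with $W$ by a metric, and consider the maps
$$
\bigl((1-s)\,dt+s\,dt',\ \rho_{(1-s)\alpha+s\alpha'}\bigr)\colon TM\to W\oplus Q,
\qquad 0\leq s\leq1.
$$
The first component vanishes on vertical vectors, and it is onto because $t$ and $t'$ are independent coordinates. The second component is onto when restricted to vertical vectors. Thus all these maps are surjective, and their kernels form the required homotopy.
\end{proof}

Pairs of foliations with this property and with trivial normal bundle were obtained by Hurder~\cite{Hu24}, by an abstract construction. The pair above is explicit and real analytic.

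\section{Conclusions and outlook}

We have used flows of vertical sections, depending on the transverse coordinates, to glue morphisms of Lie algebroids over a foliation with arithmetic holonomy. The associated foliations show that rigid secondary classes in $H^*(\WO_q)$ can be nonzero, on closed manifolds and in the real analytic category, for $q=5$ and for all $q\geq7$.

There are no rigid secondary classes in $H^*(\WO_q)$ for $q\leq2$, so the codimensions left undecided are $3$, $4$ and $6$. We have not proved that $\Delta$ is injective. In our examples the forms $c_i$ of odd index vanish identically, and classes such as $h_3c_3$ cannot be detected by them.

For the Pontryagin classes, injectivity between the range of Theorem~\ref{pontryagin} and Bott's bound $2q$ also remains open. By the product argument used above, it would be enough to find, for each $d\geq2$, a Haefliger structure of codimension $2d$ on a closed oriented $4d$-manifold with $s_{(d)}\neq0$. Our construction makes this class nonzero in codimension $2d+1$.

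\end{document}
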